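\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Pseudo-Anosovs with small entropy on surfaces with many punctures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\delta_{g,n}$ be the minimal dilatation of pseudo-Anosovs on the surface of genus $g$ with $n$ punctures.
We prove that for each $g\ge 2$,
$$n\log\delta_{g,n}=\log n-\log\log n+O(1)\quad\mbox{as } n\to\infty .$$
In particular $n\log\delta_{g,n}/\log n$ converges to $1$, which answers a question of Kin and Takasawa.
The best earlier examples have twice this entropy, asymptotically.
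Our examples are monodromies in a fiber face of a hyperbolic $3$-manifold with two cusps.
The lower bound comes from counting disjoint flat segments which start on a periodic orbit of bounded period.
\end{abstract}

\section{Introduction}

Let $\Sigma_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures.
We consider orientation preserving homeomorphisms of $\Sigma_{g,n}$, which may permute the punctures.
A pseudo-Anosov homeomorphism $\Phi$ has a dilatation $\lambda(\Phi)>1$ and an entropy $\log\lambda(\Phi)$.
We write $\delta_{g,n}$ for the smallest dilatation on $\Sigma_{g,n}$.
Its logarithm is the length of the shortest closed Teichm\"uller geodesic in the moduli space.

Penner \cite{Penner} showed that $\log\delta_{g,0}$ has order $1/g$.
Now fix $g$ and let $n$ grow.
For $g=0$ and $g=1$, the order of $\log\delta_{g,n}$ is $1/n$ \cite{HK,Tsai}, and Tsang and Zeng \cite{TZ} have found the exact value of $\delta_{0,n}$ for large $n$.
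For $g\ge2$, Tsai \cite{Tsai} discovered that the order is $(\log n)/n$.
This led Kin and Takasawa to the following problem.

\begin{prob}[{\cite[Question 1.2]{KT2}}]\label{prob_main}
For a fixed $g\ge2$, decide whether $n\log\delta_{g,n}/\log n$ converges as $n\to\infty$, and find the limit.
\end{prob}

Our main theorem solves Problem~\ref{prob_main} and also gives the next term.
Let $d(g,n)$ be the largest divisor of $g-1$ which is prime to $n$.

\begin{thm}\label{thm_main}
Fix $g\ge2$. As $n\to\infty$,
$$\frac{1-o(1)}{12(g-1)}\cdot\frac{n}{\log n}\ \le\ (\delta_{g,n})^n\ \le\ \frac{2+o(1)}{d(g,n)}\cdot\frac{n}{\log n}.$$
In particular $n\log\delta_{g,n}=\log n-\log\log n+O(1)$, and
$$\lim_{n\to\infty}\frac{n\log\delta_{g,n}}{\log n}=1 .$$
\end{thm}

Both inequalities come from explicit bounds.
For $N\ge4$, let $r_N$ be the unique real root greater than $1$ of
$$Q_N(t)=t^N-t^{N-1}-2t^2+t-1 .$$

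\begin{thm}\label{thm_upper}
Let $g\ge2$.
\begin{description}
\item[(1)] If $n\ge 2g$, then $\delta_{g,n}\le r_n$.
\item[(2)] If $d$ divides $g-1$, $\gcd(d,n)=1$ and $n\ge 2g-2+2d$, then $(\delta_{g,n})^d\le r_{\lfloor n/d\rfloor}$.
\end{description}
\end{thm}

\begin{thm}\label{thm_lower}
Let $\Phi$ be a pseudo-Anosov homeomorphism of $\Sigma_{g,n}$, $g\ge2$, with dilatation $\lambda$.
Suppose that $\Phi^m$ ($m\ge1$) fixes a point or a puncture together with all its prongs. Then
$$\lambda^{\,n+2m+6g}\,(\lambda^m-1)>1 .$$
There always exists such an $m$ with $m\le 12(g-1)$.
\end{thm}

Let us compare these results with earlier ones.
Tsai's examples give $\limsup_n n\log\delta_{g,n}/\log n\le 2(2g+1)$, see \cite{KT2}.
Using the magic manifold, Kin and Takasawa \cite{KT2} lowered the constant to $2$ along a subsequence of $n$, and along all $n$ under an arithmetic condition on $g$ (for example, when $2g+1$ is prime).
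They asked whether the bound $2$ holds for every $g$.
Theorem~\ref{thm_main} shows that it does, and that it is never sharp.
In the other direction, the best published bound that we know is due to Yazdi \cite{Yazdi1}.
It gives $\liminf_n n\log\delta_{g,n}/\log n\ge C(\varepsilon)g^{-2-\varepsilon}$ for each $\varepsilon>0$.
For other regions of the $(g,n)$-plane, see \cite{Valdivia,Yazdi2}.

The proof of Theorem~\ref{thm_upper} follows the method which Kin and Takasawa applied to braids in \cite{KT1}.
One fixes a hyperbolic $3$-manifold, reads off the topological types of the fibers in one fiber face, and controls all their dilatations by one polynomial and by the concavity of $1/\ent$.
As in \cite{KT2}, the relevant classes approach the boundary of the face.
We replace the magic manifold by new manifolds $M_q$, for which that boundary class is a once-punctured torus.

For Theorem~\ref{thm_lower}, the idea of starting from a fixed point of negative index is due to Tsai \cite{Tsai}, and it is also used in \cite{Yazdi1}.
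Those papers then count paths in a Markov partition, which loses a constant factor in the entropy.
We use instead rectangles without singularities and their diagonals, the objects from which Gu\'eritaud \cite{Gueritaud} builds Agol's veering triangulations.
If $\lambda$ is small, then many such diagonals are disjoint, and Euler's formula bounds their number sharply.

Section~\ref{section_basic} collects the facts that we quote.
In Section~\ref{section_manifold} we construct $M_q$, compute monodromies (Proposition~\ref{prop_monodromy}) and prove Theorem~\ref{thm_upper}.
Section~\ref{section_lower} contains the proofs of Theorems~\ref{thm_lower} and \ref{thm_main}.
In Section~\ref{section_further} we let the genus vary and state what remains open.

\section{Notation and basic facts}\label{section_basic}

\subsection{Pseudo-Anosov homeomorphisms}

We refer to \cite{FLP} for this subsection.
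Let $\Phi$ be pseudo-Anosov on $\Sigma_{g,n}$ with dilatation $\lambda$.
We extend $\Phi$ to the closed surface $X$ obtained by filling in the punctures.
The invariant foliations give $X$ a singular flat metric.
We draw unstable leaves horizontally and stable leaves vertically, so that $\Phi$ multiplies widths by $\lambda$ and heights by $\lambda^{-1}$.

Each $x\in X$ has cone angle $p(x)\pi$ for an integer $p(x)\ge1$.
There are $p(x)$ unstable and $p(x)$ stable half-leaves starting at $x$.
We call them the \emph{prongs} at $x$ and parametrize them by length.
They cut a neighborhood of $x$ into $2p(x)$ \emph{quadrants}.
Only a puncture can have $p(x)=1$, and $\sum_x(p(x)-2)=4g-4$. Hence
\begin{equation}\label{eq_sing}
\sharp\{x\mid p(x)=1\}\le n,\qquad \sharp\{x\mid p(x)\ge3\}\le n+4g-4 .
\end{equation}
No horizontal or vertical segment joins two periodic points.
A fixed point $x$ of $\Phi^m$ has index $1-p(x)$ if $\Phi^m$ fixes its prongs, and index $1$ otherwise.

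If $\gamma$ is an essential non-peripheral simple closed curve, then the word length of $\Phi^j(\gamma)$ in $\pi_1(\Sigma_{g,n})$ grows with exponential rate $\lambda$.
Also $\lambda(\Phi^{-1})=\lambda(\Phi)$.

\subsection{Roots of polynomials}

For $t>1$, the equation $Q_N(t)=0$ is equivalent to
\begin{equation}\label{eq_root}
t^{N-1}=2t+1+\frac{2}{t-1}.
\end{equation}
After division by $t$, the left side increases and the right side decreases from $+\infty$.
So $r_N$ is well defined.
For real $x>0$, let $s_x>1$ be the unique solution of $t^{x+36}(t^{12}-1)=1$.

\begin{lem}\label{lem_roots}
As $N,x\to\infty$, we have $r_N\to1$, $s_x\to1$ and
$$(r_N)^N=(2+o(1))\frac{N}{\log N},\qquad (s_x)^x=(1+o(1))\frac{x}{12\log x}.$$
\end{lem}

\begin{proof}
For a fixed $t>1$, both $Q_N(t)$ and $t^{x+36}(t^{12}-1)$ tend to $\infty$. Thus $r_N,s_x\to1$.
The defining equations now give $(r_N)^N\log r_N\to2$ and $(s_x)^x\log s_x\to 1/12$.
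Put $w=N\log r_N$. Then $we^w=(2+o(1))N$, so $w/\log N\to1$ and $e^w=(2+o(1))N/\log N$.
The same argument applies to $w=x\log s_x$.
\end{proof}

\subsection{Hyperbolic surface bundles over the circle}

Let $M$ be a compact orientable $3$-manifold whose interior is hyperbolic of finite volume.
We regard $a\in H^1(M;\R)$ as a homomorphism on $\pi_1(M)$, and we write $X_T(a)$ for its Thurston norm.
The monodromy of any fibration of $M$ over the circle is pseudo-Anosov.
Here and below we identify boundary circles of a fiber with punctures.
If $a$ is the class of a fibration and $T$ is a boundary torus, then the fiber has $[\Z:a(\pi_1T)]$ boundary circles on $T$.

\begin{thm}[Stallings \cite{Stallings}]\label{thm_stallings}
If $a:\pi_1(M)\to\Z$ is onto and its kernel is finitely generated, then $a$ is the class of a fibration with connected fiber $F_a$, and $\pi_1(F_a)=\ker a$.
\end{thm}

\begin{thm}[Thurston \cite{Thurston}, Fried \cite{Fried}]\label{thm_face}
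The unit ball of $X_T$ is a polyhedron.
The class of a fibration lies in the open cone $int(C_\Delta)$ over a top dimensional face $\Delta$, called a fiber face.
Every primitive integral $a\in int(C_\Delta)$ is the class of a fibration with connected fiber $F_a$, and $X_T(a)=-\chi(F_a)$.
The entropies of the monodromies extend to a continuous positive function $\ent$ on $int(C_\Delta)$ such that $1/\ent$ is concave and homogeneous of degree $1$.
\end{thm}

We also need the double cusp groups of the once-punctured torus; see \cite[Theorem B and Section 3]{Minsky} and \cite{KMS}.

\begin{thm}\label{thm_double}
Let $S$ be a once-punctured torus, and let $\gamma_0,\gamma_1$ be non-isotopic, non-separating simple closed curves on $S$.
Then
$$(S\times[0,1])\setminus\big(\gamma_0\times\{0\}\cup\gamma_1\times\{1\}\big)$$
has a complete hyperbolic metric of finite volume whose boundary consists of two totally geodesic thrice-punctured spheres.
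Its three cusps have rank one and correspond to $\gamma_0$, $\gamma_1$ and the puncture.
\end{thm}

\subsection{Fixed point classes}

A homeomorphism of a closed surface of genus $g\ge2$ is isotopic to one in the standard Nielsen--Thurston form of Jiang and Guo \cite{JG}.
Such a map preserves a family of disjoint annuli.
The complementary \emph{pieces} have negative Euler characteristic, and the first return map to each piece is periodic or pseudo-Anosov.
The following is part of the classification of fixed point classes in \cite[Section 3]{JG}; see also \cite[Section 10.2]{Liu}.

\begin{thm}\label{thm_JG}
An orientation preserving map in standard form has a fixed point class of negative index in each of the following cases.
\begin{description}
\item[(1)] It is the identity on some piece.
\item[(2)] It preserves a pseudo-Anosov piece, and it fixes the prongs at an interior singularity or at a boundary circle of that piece.
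\end{description}
\end{thm}

The existence of a fixed point class of negative index is a homotopy invariant.

\section{The manifolds $M_q$}\label{section_manifold}

\subsection{Construction}

Fix an odd integer $q=2k+1\ge3$.
Let $S$ be a torus with one boundary circle, based at a point of $\partial S$.
We choose standard generators $h,c$ of $\pi_1(S)$, so that $\partial S$ represents $[h,c]=hch^{-1}c^{-1}$.
Define an automorphism $\theta$ and an element $\xi$ of $\pi_1(S)$ by
$$\theta(h)=c^{k}h^{-1}c^{k+1},\qquad \theta(c)=c^{-1},\qquad \xi=c^kh^{-1}c^{-1}.$$
Then
$$\theta([h,c])=c^kh^{-1}c^{-1}hc^{1-k}=\xi[h,c]\xi^{-1}.$$
So the automorphism $w\mapsto\xi^{-1}\theta(w)\xi$ fixes $[h,c]$.
By Nielsen's theorem, it is induced by a homeomorphism $\psi:S\to S$ which is the identity on $\partial S$.

Let $\gamma$ be a simple closed curve in the interior of $S$, freely homotopic to $h$.
We define $M_q$ to be the exterior of $\gamma\times\{1/2\}$ in the mapping torus
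$$S\times[0,1]\,/\,(x,1)\sim(\psi(x),0).$$
It has two boundary tori: $T_0$ around $\gamma\times\{1/2\}$, and $T_1$ coming from $\partial S$.

\begin{lem}\label{lem_hyperbolic}
The interior of $M_q$ is hyperbolic of finite volume.
\end{lem}

\begin{proof}
Cut the interior along the thrice-punctured sphere $(int(S)\setminus\gamma)\times\{1/2\}$.
The result is the manifold of Theorem~\ref{thm_double} for the curves $\gamma$ and $\psi(\gamma)$.
These curves are not isotopic, since their homology classes are $h$ and $-h+qc$.

A homeomorphism between hyperbolic thrice-punctured spheres is isotopic to an isometry.
So we can reglue the two geodesic boundary components by an isometry (cf.\ \cite{Adams}).
In each rank one cusp, take the horospherical annulus whose closed horocycles have a fixed small length.
These annuli match up to form tori. Hence the glued metric is complete.
\end{proof}

\subsection{Fundamental group and cohomology}

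Let $Y$ be the exterior of $\gamma\times\{1/2\}$ in $S\times[0,1]$.
It is the union of two thickened copies of $S$ along the pair of pants $S\setminus\gamma$, whose group is generated by $h$ and $chc^{-1}$.
Write $h,c$ for the generators in $S\times\{0\}$ and $h',c'$ for those in $S\times\{1\}$.
Van Kampen's theorem gives the relations $h'=h$ and $c'hc'^{-1}=chc^{-1}$.
With $\mu=c^{-1}c'$ we get
$$\pi_1(Y)=\langle h,\mu,c\mid [h,\mu]=1\rangle,\qquad \pi_1(T_0)=\langle h,\mu\rangle .$$

Gluing the top to the bottom adds a stable letter $\sigma$, and $\pi_1(T_1)=\langle[h,c],\sigma\rangle$.
With $\tau=\xi\sigma$ we obtain
\begin{equation}\label{eq_group}
\pi_1(M_q)=\big\langle h,\mu,c,\tau\ \big|\ [h,\mu]=1,\ \ \tau h\tau^{-1}=c^kh^{-1}c^{k+1},\ \ \tau c\mu\tau^{-1}=c^{-1}\big\rangle .
\end{equation}

The abelianized relations are $2h=qc$ and $\mu=-2c$.
Hence $H^1(M_q;\R)$ consists of the classes $a=(d,\nu)\in\R^2$ defined by
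$$a(h)=qd,\qquad a(c)=2d,\qquad a(\mu)=-4d,\qquad a(\sigma)=\nu .$$
We have $a(\xi)=-3d$, and so $a(\tau)=\nu-3d$.
Since $q$ is odd, $a$ is integral exactly when $d,\nu\in\Z$, and it is primitive exactly when in addition $\gcd(d,\nu)=1$.
The class $(0,1)$ is dual to $S\times\{0\}$.

\begin{lem}\label{lem_boundary}
If $a=(d,\nu)$ is the class of a fibration and $d,\nu>0$, then the fiber has $d+\nu$ boundary circles.
\end{lem}

\begin{proof}
There are $\gcd(qd,4d)=d$ circles on $T_0$ and $\gcd(0,\nu)=\nu$ circles on $T_1$.
\end{proof}

\subsection{Monodromy}

\begin{prop}\label{prop_monodromy}
For each integer $\nu\ge q$, the class $a=(1,\nu)$ is the class of a fibration of $M_q$.
Its fiber has Euler characteristic $-(\nu+q)$, and its monodromy has dilatation at most $r_{\nu+1}$.
\end{prop}

\begin{proof}
\emph{Step 1. New generators.}
The class $a$ maps $\langle h,\mu\rangle\cong\Z^2$ onto $\Z$.
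Choose a basis $\rho,\omega$ of this group with $a(\rho)=1$ and $a(\omega)=0$.
Then $h=\rho^q\omega^{\alpha}$ and $\mu=\rho^{-4}\omega^{\beta}$ for some integers $\alpha,\beta$.
Define elements $b_i,\tau_i\in\ker a$ $(i\in\Z)$ by
$$c=b_1\rho^2,\qquad \tau=\tau_0\rho^{\nu-3},\qquad b_{i+1}=\rho b_i\rho^{-1},\qquad \tau_{i+1}=\rho\tau_i\rho^{-1}.$$

We rewrite the last two relations of (\ref{eq_group}) by moving all powers of $\rho$ to the right.
Put
$$W=(b_1b_3\cdots b_{q-2})\,\omega^{-\alpha}\,(b_0b_2\cdots b_{q-1}).$$
Then
\begin{align*}
\tau h\tau^{-1}&=\tau_0\,\omega^{\alpha}\tau_q^{-1}\rho^q, &
c^kh^{-1}c^{k+1}&=W\rho^q,\\
\tau c\mu\tau^{-1}&=\tau_0\,b_{\nu-2}\,\omega^{\beta}\tau_{-2}^{-1}\rho^{-2}, &
c^{-1}&=b_{-1}^{-1}\rho^{-2}.
\end{align*}
We conjugate the second line by $\rho^2$.
This shows that $\pi_1(M_q)$ has generators $\rho,\omega,b_0,\tau_0$ and relations
\begin{equation}\label{eq_relations}
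[\rho,\omega]=1,\qquad \tau_q=W^{-1}\tau_0\,\omega^{\alpha},\qquad b_\nu=\tau_2^{-1}b_1^{-1}\tau_0\,\omega^{-\beta}.
\end{equation}

\emph{Step 2. The kernel.}
Let $\mathbb F$ be the free group on the $\nu+q+1$ letters
$$\omega,\qquad b_0,\dots,b_{\nu-1},\qquad \tau_0,\dots,\tau_{q-1}.$$
Since $\nu\ge q\ge3$, the following formulas define an endomorphism $\Psi$ of $\mathbb F$:
\begin{align*}
\Psi(\omega)&=\omega,\\
\Psi(b_i)&=b_{i+1}\quad(i<\nu-1), & \Psi(b_{\nu-1})&=\tau_2^{-1}b_1^{-1}\tau_0\,\omega^{-\beta},\\
\Psi(\tau_i)&=\tau_{i+1}\quad(i<q-1), & \Psi(\tau_{q-1})&=W^{-1}\tau_0\,\omega^{\alpha}.
\end{align*}
The image of $\Psi$ contains every letter except possibly $b_0$ and $\tau_0$.
The formula for $\Psi(b_{\nu-1})$ shows that it contains $\tau_0$.
It then contains $W$, and hence $b_0$, which occurs in $W$ exactly once.
So $\Psi$ is onto. It is an automorphism because $\mathbb F$ is Hopfian.

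Consider the presentation $\langle\mathbb F,\rho\mid\rho w\rho^{-1}=\Psi(w)\rangle$ of $\mathbb F\rtimes_\Psi\Z$.
Eliminating the letters $b_i,\tau_i$ with $i\ge1$ leaves exactly the relations (\ref{eq_relations}).
Thus $\pi_1(M_q)=\mathbb F\rtimes_\Psi\Z$ and $\ker a=\mathbb F$.
By Lemma~\ref{lem_hyperbolic} and Theorem~\ref{thm_stallings}, $a$ is the class of a fibration whose fiber has Euler characteristic $1-(\nu+q+1)$.
The monodromy is pseudo-Anosov, and it induces $\Psi^{\pm1}$ up to an inner automorphism.

\emph{Step 3. Growth.}
Put $r=r_{\nu+1}$. We give the letters and their inverses the weights
$$|\omega|=0,\qquad |b_i|=r^i,\qquad |\tau_i|=\frac{r^i}{r-1}.$$
The weight of a word, reduced or not, is the sum of the weights of its letters.
By (\ref{eq_root}),
\begin{align*}
|\Psi(b_{\nu-1})|&=\frac{r^2+1}{r-1}+r=2r+1+\frac2{r-1}=r^{\nu},\\
|\Psi(\tau_{q-1})|&=(1+r+\dots+r^{q-1})+\frac1{r-1}=\frac{r^q}{r-1}.
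\end{align*}
So substitution by $\Psi$ multiplies the weight of every word by $r$.
For a fixed word $w$, the unreduced word $\Psi^j(w)$ therefore has $O(r^j)$ letters other than $\omega^{\pm1}$.
Each of these creates a bounded number of letters $\omega^{\pm1}$ at the next step, and $\omega$ itself is fixed.
Hence $\Psi^j(w)$ has length $O(1+r+\dots+r^j)=O(r^j)$, and the dilatation is at most $r$.
\end{proof}

\subsection{Fiber face and proof of Theorem~\ref{thm_upper}}

\begin{prop}\label{prop_face}
There is a fiber face $\Delta$ of $M_q$ such that $int(C_\Delta)$ contains all classes $(d,\nu)$ with $\nu\ge qd>0$.
For these classes,
$$X_T(d,\nu)=\nu+qd,\qquad \ent(d,\nu)\le\frac1d\log r_{\lfloor\nu/d\rfloor+1}.$$
\end{prop}

\begin{proof}
By Proposition~\ref{prop_monodromy}, $X_T(1,\nu)=\nu+q$ for all integers $\nu\ge q$.
By convexity this holds for all real $\nu\ge q$.
So $X_T$ is linear on the cone $\nu\ge qd>0$, and this cone lies over a single closed edge $\Delta$ of the unit polygon.
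The classes $(1,\nu)$ with integer $\nu\ge q$ are classes of fibrations.
By Theorem~\ref{thm_face}, $\Delta$ is a fiber face and these classes lie in $int(C_\Delta)$.
The whole cone then lies in $int(C_\Delta)$ by convexity.

The function $\nu\mapsto1/\ent(1,\nu)$ is positive and concave on $[q,\infty)$, so it is non-decreasing.
Therefore
$$d\cdot\ent(d,\nu)=\ent(1,\nu/d)\le\ent(1,\lfloor\nu/d\rfloor)\le\log r_{\lfloor\nu/d\rfloor+1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_upper}]
Claim (1) is the case $d=1$ of (2). For (2), we set
$$q=1+\frac{2(g-1)}{d},\qquad \nu=n-d .$$
Then $q\ge3$ is odd, $\gcd(d,\nu)=1$ and $\nu\ge 2g-2+d=qd$.
So $(d,\nu)$ is a primitive class in the cone of Proposition~\ref{prop_face}.
By Lemma~\ref{lem_boundary}, its fiber has $d+\nu=n$ boundary circles.
Its Euler characteristic is $-(\nu+qd)=2-2g-n$, so its genus is $g$.
Since $\lfloor\nu/d\rfloor+1=\lfloor n/d\rfloor$, Proposition~\ref{prop_face} gives the bound.
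\end{proof}

\section{Periodic points and rectangles}\label{section_lower}

In this section $\Phi$ is a pseudo-Anosov homeomorphism of $\Sigma_{g,n}$, $g\ge2$, with dilatation $\lambda$.
We regard it as a map of the closed flat surface $X$.

\subsection{A periodic point of small period}

\begin{lem}\label{lem_period}
For some $m$ with $1\le m\le12(g-1)$, the map $\Phi^m$ fixes a point of $X$ together with all its prongs.
\end{lem}

\begin{proof}
Forget the punctures, and isotope $\Phi:X\to X$ to a map $f$ in standard form.
Take any piece $E$, and let $i$ be its period under $f$. Then $i|\chi(E)|\le2g-2$.

Suppose that $f^i|_E$ is periodic of order $j$.
If $E$ has boundary, then the quotient is an orientable hyperbolic orbifold with boundary, whose Euler characteristic is at most $-1/6$. So $j\le6|\chi(E)|$.
If $E=X$, then $j\le4g+2\le6|\chi(E)|$ by Wiman's bound.

Suppose that $f^i|_E$ is pseudo-Anosov. The Euler--Poincar\'e formula reads
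$$\sum(p-2)+\sum p'=2|\chi(E)|,$$
where $p\ge3$ runs over the numbers of unstable prongs at interior singularities, and $p'$ over those at boundary circles.
Since $p\le3(p-2)$, the total number of these prongs is between $1$ and $6|\chi(E)|$.
So for some $j\le6|\chi(E)|$, the map $f^{ij}$ fixes one of them, and hence all prongs at the same singularity or boundary circle.

In both cases put $m=ij\le12(g-1)$.
Theorem~\ref{thm_JG} applies to the standard form of $f^m$.
Thus $\Phi^m$ has a fixed point class of negative index.
This class is finite, so it contains a fixed point of negative index, and $\Phi^m$ fixes the prongs at that point.
\end{proof}

\subsection{Rectangles}

We turn to the inequality of Theorem~\ref{thm_lower}.
Let $x_0\in X$ be the given point.
The left side of the inequality increases with $m$, so we may take $m$ to be the least positive integer such that $\Phi^m$ fixes $x_0$ and its prongs.
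Then each quadrant at $x_0$ has period exactly $m$.
Put $\Lambda=\lambda^m$. The inequality is trivial if $\Lambda\ge2$, so from now on we assume
$$1<\Lambda<2 .$$

Let $O$ be the orbit of $x_0$.
It has at most $m$ points, and $\Phi^m$ fixes every prong at every point of $O$.
Let
$$Z=O\cup\{x\in X\mid p(x)\ne2\}.$$
All points of $Z$ are periodic, so a prong at a point of $Z$ contains no other point of $Z$.

A \emph{rectangle} is a locally isometric map $R:[0,a]\times[0,b]\to X$ which preserves the horizontal and vertical directions and satisfies
$$R(0,0)\in O,\qquad R^{-1}(Z)=\{(0,0),(a,b)\}.$$
It need not be injective.
We call $R(0,0)$ its \emph{base}, $R(a,b)$ its \emph{tip}, the segment between them its \emph{diagonal}, and $a/b$ its \emph{modulus}.
We call $R$ \emph{positive} if it preserves orientation and \emph{negative} otherwise.
The image $\Phi(R)$ is a rectangle of the same sign, whose modulus is $\lambda^2$ times that of $R$.

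\begin{lem}\label{lem_exist}
Each quadrant at $x_0$ is the base quadrant of some rectangle.
In particular there are rectangles of both signs.
\end{lem}

\begin{proof}
Take a small flat box of height $b$ in the quadrant, with a corner at $x_0$, and prolong it horizontally.
Suppose that it never meets $Z$ again.
Applying powers of $\Phi^{-m}$, we find arbitrarily large immersed flat disks which miss $Z$.
This is impossible, since $X$ has finite diameter.
So there is a first moment at which the right side meets $Z$.
This happens at a positive height, because the bottom side lies on a prong.
Cutting the box at that height gives a rectangle.
\end{proof}

The next lemma says that a prong must travel far before it returns to a side of a rectangle.

\begin{lem}\label{lem_return}
Let $R$ be a rectangle of width $a$ and height $b$.
\begin{description}
\item[(1)] If an unstable prong $u$ at a point of $O$ satisfies $u(A)=R(0,y)$ with $0<y\le b$, then $(\Lambda-1)A\ge a$.
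\item[(2)] If a stable prong $s$ at a point of $O$ satisfies $s(B)=R(x,0)$ with $0<x\le a$, then $(\Lambda-1)B\ge b$.
\end{description}
\end{lem}

\begin{proof}
Claim (2) is claim (1) for $\Phi^{-1}$.
To prove (1), put $\ell=(\Lambda-1)A>0$ and suppose that $\ell<a$.
The map $\Phi^m$ preserves $u$, the stable prong containing the left side of $R$, and the orientation of $X$.
Hence $u(A+\ell)=R(0,y/\Lambda)$, and $u$ crosses the left side in the same direction at the times $A$ and $A+\ell$.

\emph{Case 1: $u$ is entering $R$.}
Then $u(A+t)=R(t,y)$ for $0\le t\le\ell$, and so
$$R(\ell,y)=R(0,y/\Lambda).$$
The two local charts given by $R$ at this point have the same horizontal direction, namely that of $u$.
They induce the same orientation, so they also have the same vertical direction.
Moving down by $y/\Lambda$ in both charts, we get $R(\ell,y-y/\Lambda)=R(0,0)\in Z$.
This contradicts $0<\ell<a$.
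Thus (1) holds whenever the prong is entering $R$.

\emph{Case 2: $u$ is leaving $R$.}
Following $u$ backwards from the time $A+\ell$, we get $R(\ell,y/\Lambda)=R(0,y)$, and again the two charts agree.
Moving down by $y/\Lambda$ gives
$$R(\ell,0)=R(0,y-y/\Lambda),$$
with the same horizontal direction.
So the unstable prong along the bottom of $R$ meets the left side at time $\ell$, and it is entering $R$.
Case 1 applied to this prong gives $(\Lambda-1)\ell\ge a>\ell$, which contradicts $\Lambda<2$.
\end{proof}

\begin{cor}\label{cor_tip}
The tip of a rectangle does not belong to $O$.
\end{cor}

\begin{proof}
Otherwise $R^*(x,y)=R(a-x,b-y)$ is also a rectangle.
The prong along the bottom of $R$ reaches $R^*(0,b)$ at time $a$.
Lemma~\ref{lem_return} then gives $\Lambda\ge2$.
\end{proof}

\begin{lem}\label{lem_disjoint}
Let $R_1,R_2$ be rectangles, and suppose that the larger of their moduli is at most $(\Lambda-1)^{-2}$ times the smaller.
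\begin{description}
\item[(1)] Their diagonals are embedded arcs, and these have disjoint interiors if $R_1\ne R_2$.
\item[(2)] If $R_1\ne R_2$ have the same sign and the same tip $z$, then $p(z)\ne1$.
\end{description}
\end{lem}

\begin{proof}
Let $a_i$ and $b_i$ be the width and height of $R_i$.
In each part we place the two domains in the plane so that the two maps agree on an open set.
They then agree on the whole intersection of the domains, which is convex.
In particular, if the base or tip of one domain lies in the other domain, then it is the base or tip of that domain.

We use the following observation.
Suppose that the horizontal side through the base of $R_2$ meets the vertical side through the base of $R_1$, at a point which is interior to both sides.
The two parts of Lemma~\ref{lem_return} give $(\Lambda-1)a_2>a_1$ and $(\Lambda-1)b_1>b_2$. Therefore
\begin{equation}\label{eq_moduli}
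\frac{a_2/b_2}{a_1/b_1}>(\Lambda-1)^{-2},
\end{equation}
contrary to the assumption.
So this configuration cannot occur, and neither can the one with $R_1$ and $R_2$ exchanged.

(1) Suppose that an interior point of the diagonal of $R_1$ and an interior point of the diagonal of $R_2$ have the same image in $X$.
We allow $R_1=R_2$, provided that the two points are different.
Place the domains so that the two points coincide and the maps agree near them.

If the two plane diagonals are collinear, then they are equal, since neither has an endpoint in the interior of the other.
By Corollary~\ref{cor_tip} the two bases coincide.
Then $R_1=R_2$ and the two points are the same, which we excluded.

So the diagonals cross transversally, and the endpoints of each lie outside the other domain.
Take coordinates in which the domain of $R_1$ is $[0,a_1]\times[0,b_1]$, with its base at the origin.
The diagonal of $R_2$ passes from the left or top side of this domain to its bottom or right side.
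If it met the left and bottom sides, then the domain of $R_2$ would contain $(0,0)$.
If it met the top and right sides, then that domain would contain $(a_1,b_1)$.
Hence it meets two opposite sides.

Suppose that these are the left and right sides.
Then the horizontal range of $R_2$ contains $[0,a_1]$ in its interior.
The vertical range of $R_2$ contains neither $0$ nor $b_1$, so it lies in $(0,b_1)$.
This is the excluded configuration.
If they are the top and bottom sides, we get the same configuration with $R_1$ and $R_2$ exchanged.

Finally, the two endpoints of a diagonal are distinct by Corollary~\ref{cor_tip}, and its interior misses $Z$. This proves (1).

(2) Suppose that $p(z)=1$.
There are only two quadrants at $z$, one for each sign, so $R_1$ and $R_2$ occupy the same quadrant at $z$.
Place the domains as $[0,a_i]\times[0,b_i]$ with both tips at the origin, so that the bases are $(a_i,b_i)$.
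Since $R_1\ne R_2$, neither base lies in the other domain.
We may therefore assume $a_2>a_1$ and $b_2<b_1$.
The point $(a_1,b_2)$ gives the excluded configuration.
\end{proof}

\subsection{The graph of diagonals}

Let $L\ge0$ be the largest integer such that
\begin{equation}\label{eq_L}
\lambda^L(\Lambda-1)\le1 .
\end{equation}

\begin{prop}\label{prop_count}
$L\le n+2m+6g-6$.
\end{prop}

\begin{proof}
We may assume that $L>m$.
By Lemma~\ref{lem_exist}, there are a positive rectangle $R$ and a negative rectangle $R'$.
After applying a suitable power of $\Phi$ to each, we may assume that both moduli lie in $[1,\lambda^2)$.
The $2L$ distinct rectangles
$$\Phi^i(R),\quad\Phi^i(R')\qquad(0\le i<L)$$
have moduli in $[1,\lambda^{2L})$.
By (\ref{eq_L}), Lemma~\ref{lem_disjoint} applies to any two of them.
So their diagonals $e_i,e_i'$ form a graph $\Gamma$ with $2L$ edges, embedded in $X$.
Each edge joins a point of $O$ to a point of $Z\setminus O$.
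Every point of $O$ is a vertex, since $L>m$.

Suppose that the tip of $R$ is $1$-pronged.
By Lemma~\ref{lem_disjoint}(2), the tips of the $\Phi^i(R)$ are $L$ distinct $1$-pronged points.
Then $L\le n$ by (\ref{eq_sing}), and we are done.
The same applies to $R'$.
So we may assume that all tips have at least $3$ prongs.
By (\ref{eq_sing}), the number $V$ of vertices of $\Gamma$ satisfies
\begin{equation}\label{eq_V}
V\le m+n+4g-4 .
\end{equation}

A \emph{face} is a component of $X\setminus\Gamma$.
Let $D$ be the number of faces which are disks.
The other faces have non-positive Euler characteristic, so $2-2g\le V-2L+D$.
Since $\Gamma$ is bipartite, each disk face has an even number of sides.
Let $D_2$ be the number of \emph{bigons}, that is, disk faces with two sides.
The two sides of a bigon are distinct edges, because $X$ is not a sphere.
Counting sides gives $2D_2+4(D-D_2)\le4L$, that is, $D\le L+D_2/2$.
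Together with (\ref{eq_V}), this yields
\begin{equation}\label{eq_euler}
L\le V+2g-2+\frac{D_2}2\le n+m+6g-6+\frac{D_2}{2}.
\end{equation}

Now we look at the $2L$ corners of faces at the points of $O$.
The edges of $\Gamma$ start in $2m$ different quadrants.
Those in one quadrant are $e_i,e_{i+m},e_{i+2m},\dots$ or $e'_i,e'_{i+m},e'_{i+2m},\dots$.
They occur in this order, because their slopes are monotone.
Call a corner \emph{thin} if it lies inside one quadrant, between two consecutive edges of such a list.
There are $2(L-m)$ thin corners, so exactly $2m$ corners at $O$ are not thin.
Each bigon has one corner at $O$.
If no bigon has a thin corner, then $D_2\le2m$, and (\ref{eq_euler}) proves the proposition.

It remains to treat a bigon $U$ with a thin corner, say between $e_i$ and $e_{i+m}$.
For $0\le j<L-m$, put $U_j=\Phi^{j-i}(U)$.
This is an open disk bounded by $e_j\cup e_{j+m}$, and its corner at $O$ is thin.
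It contains no point of $O$, because $U$ contains none and $O$ is invariant.
If an edge of $\Gamma$ met $U_j$, then its interior would lie in $U_j$.
Its endpoint in $O$ would be the corner of $U_j$, and it would start inside the thin corner, which is impossible.
Hence the $U_j$ are $L-m$ distinct faces, and they are pairwise disjoint.

The sides of $U_j$ are straight.
By the Gauss--Bonnet formula, the sum of its two angles equals $\pi\sum_{x\in U_j}(2-p(x))$.
This sum is positive, so $U_j$ contains a $1$-pronged point.
Therefore $L-m\le n$, which completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm_lower} and \ref{thm_main}}

\begin{proof}[Proof of Theorem~\ref{thm_lower}]
By the choice of $L$ we have $\lambda^{L+1}(\lambda^m-1)>1$.
By Proposition~\ref{prop_count} we have $L+1\le n+2m+6g$. This gives the inequality.
The last assertion is Lemma~\ref{lem_period}.
\end{proof}

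\begin{proof}[Proof of Theorem~\ref{thm_main}]
Put $x=n/(g-1)$ and $t=(\delta_{g,n})^{g-1}$.
Apply Theorem~\ref{thm_lower} to a pseudo-Anosov realizing $\delta_{g,n}$, with $m\le12(g-1)$.
Since $6g\le12(g-1)$, we have $n+2m+6g\le(x+36)(g-1)$.
Thus $t^{x+36}(t^{12}-1)>1$, that is, $t>s_x$.
By Lemma~\ref{lem_roots},
\begin{equation}\label{eq_low}
(\delta_{g,n})^n=t^x>(s_x)^x=(1+o(1))\frac{x}{12\log x}.
\end{equation}

Next put $d=d(g,n)$ and $N=\lfloor n/d\rfloor$.
For $n\ge4g-4$, Theorem~\ref{thm_upper}(2) and Lemma~\ref{lem_roots} give
\begin{equation}\label{eq_up}
(\delta_{g,n})^n\le(r_N)^{N+1}=(2+o(1))\frac{n/d}{\log(n/d)}.
\end{equation}
For fixed $g$, both $\log x$ and $\log(n/d)$ are $\log n+O(1)$.
This proves the two inequalities, and the remaining claims follow by taking logarithms.
\end{proof}

\section{Further discussion}\label{section_further}

\subsection{Varying the genus}

The error terms in (\ref{eq_low}) and (\ref{eq_up}) depend only on $x$ and on $n/d\ge x$, respectively.
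If $n$ is prime to $g-1$, then $n/d=x$, and we obtain an estimate whose constants do not depend on the genus.

\begin{cor}
There is an absolute constant $C$ with the following property.
If $g\ge2$, $\gcd(n,g-1)=1$ and $x=n/(g-1)\ge C$, then
$$\frac1{13}\cdot\frac{x}{\log x}\ \le\ (\delta_{g,n})^n\ \le\ 3\cdot\frac{x}{\log x}.$$
\end{cor}

The examples behind this corollary all have $q=3$.
They are monodromies in one fiber face of the single manifold $M_3$.

\subsection{The constant term}

Theorem~\ref{thm_main} determines $(\delta_{g,n})^n$ up to a bounded factor, but we have not determined that factor.
In particular we do not know whether our examples realize $\delta_{g,n}$.
Their dilatations are bounded in terms of $d(g,n)$, which suggests that the constant term of $n\log\delta_{g,n}$ may depend on $n$ modulo $g-1$.

\begin{prob}
Fix $g\ge2$. Is it true that
$$(\delta_{g,n})^n=\frac{2+o(1)}{d(g,n)}\cdot\frac{n}{\log n}\qquad(n\to\infty)\,?$$
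For large $n$, is $\delta_{g,n}$ realized by the monodromy of a fibration of some $M_q$, or of a Dehn filling of $M_q$ along $T_0$?
\end{prob}

\end{document}
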